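\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage[parfill]{parskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\les}{\lesssim}
\newcommand{\Ob}{\overline{O}}
\DeclareMathOperator{\Div}{div}
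\DeclareMathOperator{\diam}{diam}

\title[Partial regularity up to a rough boundary]{Partial regularity for the Navier--Stokes equations up to a rough boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35Q30, 35B65. Secondary: 76D07, 42B37.}
\keywords{Partial regularity, suitable weak solutions, uniform domains, porosity, Stokes semigroup}

\begin{document}

\begin{abstract}
Let $O\subseteq\R^3$ be a bounded uniform domain, for instance a Lipschitz domain or a domain with a snowflake boundary. For every datum of finite energy we construct a Leray--Hopf solution of the Navier--Stokes equations with no-slip condition whose singular set in $\Ob\times(0,\infty)$ is closed and has one-dimensional parabolic Hausdorff measure zero. Off this set the local energy decays at a subcritical rate. If $O$ is $C^1$ or convex, or more generally Lipschitz with Neumann exponent above $\frac12$, then the solution is also H\"older continuous there, up to the boundary. Earlier boundary versions of the Caffarelli--Kohn--Nirenberg theorem require more than $C^1$. The main tool is a local energy inequality that contains no pressure.
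\end{abstract}
\maketitle

\section{Introduction}

Our point of departure is the partial regularity theory for the Navier--Stokes equations
\begin{equation}\label{eq:NS}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \Div u=0,\qquad u|_{\partial O}=0,\qquad u(0)=u_0
\end{equation}
in a domain $O\subseteq\R^3$. Leray's weak solutions~\cite{Leray} exist for all times. Building on work of Scheffer~\cite{Scheffer}, Caffarelli, Kohn and Nirenberg~\cite{CKN} showed that the interior singular set of a suitable weak solution is a null set for the one-dimensional parabolic Hausdorff measure $\cP^1$. See also~\cite{Lin}. By Wolf's local pressure method~\cite{Wolf}, the interior theory needs no assumption on $O$.

At the boundary the geometry matters. Seregin~\cite{Seregin} extended the theorem to flat boundaries, and Seregin, Shilkin and Solonnikov~\cite{SSS} extended it to $C^2$ boundaries. To our knowledge, the weakest assumption under which partial boundary regularity is known is due to Breit~\cite{Breit}. He needs charts of class $W^{2-1/m,m}$ with $m>\frac{15}4$, and such charts are $C^{1,1/5}$. These works estimate $\nabla^2u$ and $\nabla p$ up to the boundary. Estimates of that kind fail in $C^1$ domains, already for the Laplacian~\cite{JK}. The linear theory has recently advanced a great deal in $C^1$ and Lipschitz domains~\cite{BG,GS,Liang,Shen}, but we know of no partial regularity theorem there. This leaves two questions.
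\begin{enumerate}
\item Does partial regularity hold up to the boundary of a Lipschitz domain, or even of a fractal one?
\item What replaces the local energy inequality when the pressure is not known to be a function?
\end{enumerate}
The following example suggests what regularity should mean at a rough boundary. It serves as motivation only.

\begin{example}
Let $q$ be harmonic with vanishing normal derivative, and let $c$ be a smooth function of time. Then $u=c(t)\nabla q$ solves the differential equations in~\eqref{eq:NS} with $p=-c'q-\frac12|u|^2$, and it is tangential to the boundary. If $c$ varies quickly, one expects viscosity to correct this flow only in a thin layer. Along an edge of opening $\omega\in(\pi,2\pi)$ we can take $q=\varrho^{\pi/\omega}\cos(\pi\vartheta/\omega)$, whose gradient is unbounded. So a pressure that is irregular in time can create large velocities at an edge. What survives is De Giorgi's bound $\int_{B(x,\rho)\cap O}|\nabla q|^2\les\rho^{1+2\alpha}$ for some $\alpha>0$. It is subcritical, because the scaling of~\eqref{eq:NS} corresponds to $\alpha=0$.
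\end{example}

Accordingly, we call a point of $\Ob\times(0,\infty)$ \emph{regular} if there is $\beta>0$ such that
\[
\sup_{|t'-t|<\rho^2}\int_{B(x,\rho)}|u(t')|^2+\int_{t-\rho^2}^{t+\rho^2}\int_{B(x,\rho)}|\nabla u|^2\les\rho^{1+2\beta}
\]
for all $(x,t)$ near that point and all $\rho>0$. Our main result reads as follows. Suitable solutions are introduced in Definition~\ref{def:suitable}, and the precise statements are Theorems~\ref{thm:existence}, \ref{thm:main} and~\ref{thm:holder}.

\begin{thm}
Let $O\subseteq\R^3$ be a bounded uniform domain. Every solenoidal datum of finite energy has a suitable solution. The singular set of any suitable solution is closed in $\Ob\times(0,\infty)$ and has $\cP^1$-measure zero. Near regular points in $O\times(0,\infty)$ the solution is H\"older continuous.
\end{thm}

In particular, the points of $\Ob\times(0,\infty)$ at which interior singularities accumulate form a $\cP^1$-null set.

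\begin{example}
All bounded Lipschitz domains and all bounded non-tangentially accessible domains are uniform. So is a finite cylinder over the von Koch snowflake. No thickness of the complement is required.
\end{example}

The singular set captures every breakdown of the solution; see Proposition~\ref{prop:times}.

\begin{thm}
A suitable solution has no singular point at time $t_0$ if and only if it belongs to the Serrin class $L^4_tH^1_x$ near $t_0$.
\end{thm}

Whether the velocity is continuous at a regular boundary point depends on the H\"older exponent $\alpha(O)$ of the Neumann problem for the Laplacian (Definition~\ref{def:exponent}). The following is part of Corollary~\ref{cor:classical}.

\begin{thm}
Let $O$ be a bounded Lipschitz domain with $\alpha(O)>\frac12$, for example a $C^1$ domain or a convex domain. Then every suitable solution is locally H\"older continuous in $\Ob\times(0,\infty)$ outside a closed set of $\cP^1$-measure zero.
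\end{thm}

We do not claim that the velocity is bounded near regular boundary points of every Lipschitz or uniform domain. We do not know whether this is true.

One step of the proof has a parallel in the work of Bechtel and B\"ohnlein~\cite{BB} on Hardy spaces over rough open sets. There, a conservation property fails near the Dirichlet boundary, with a defect of profile $(1+\delta/r)^{-1}$, where $\delta$ is the distance to that boundary. They use no charts. Instead, they treat pieces near the boundary as a separate kind of atom and sum the defect by porosity. We apply a similar mechanism to incompressibility in Proposition~\ref{prop:pressure}. From their paper we use the estimate for boundary strips, but not the Hardy space theory itself.

Some other ingredients have precedents. Pressure estimates above the scale of the resolvent are central in the work of Geng and Shen~\cite{GS}. Decay of the pressure in the resolvent parameter and non-local Caccioppoli inequalities were studied by Tolksdorf~\cite{T20,T22}. John subdomains and Meyers' estimate were used for stationary flows over rough boundaries in~\cite{HPZ}.

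\subsection*{Notation}
Write $B(x,\rho)$ for Euclidean balls, $O(x,\rho)\coloneqq B(x,\rho)\cap O$, and $\delta(x)$ for the distance from $x$ to $\partial O$. For $z=(x,t)$ put $Q(z,\rho)\coloneqq B(x,\rho)\times(t-\rho^2,t+\rho^2)$. The measure $\cP^1$ is the Hausdorff measure obtained from coverings by such cylinders with gauge $\rho$. Functions on $O$, including gradients, are extended by zero. The $L^2$ inner product is $(\cdot,\cdot)$, and $(f)_D$ is the average over $D$. We abbreviate
\[
\|f\|_{x,\rho}\coloneqq\|f\|_{L^2(B(x,\rho))},\qquad T_\mu(f;x,\rho)\coloneqq\sum_{j\ge0}2^{-j\mu}\|f\|_{x,2^j\rho}.
\]
Unless stated otherwise, implicit constants depend only on the geometry and on the fixed exponents.

\section{Geometric framework and the Stokes operator}

\subsection{The geometric setup}

\begin{assumption}
Throughout, $O\subseteq\R^3$ is a bounded \textbf{uniform domain}. That is, there is $K_0$ such that any $y,z\in O$ are joined by a curve $\Gamma\colon[0,\ell]\to O$, parametrized by arc length, with
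\[
\ell\le K_0|y-z|\qquad\text{and}\qquad\min(t,\ell-t)\le K_0\,\delta(\Gamma(t))\quad(0\le t\le\ell).
\]
\end{assumption}

It follows that $O(x,\rho)$ contains a ball of radius comparable to $\rho$ whenever $x\in\Ob$ and $\rho\le2\diam O$. Thus $\partial O$ is porous. By the strip estimate for porous sets~\cite[Sec.~2.1]{BB}, there is $\eta\in(0,1)$ such that
\begin{equation}\label{eq:strip}
|\{y\in O(x,\rho):\delta(y)<s\}|\les s^\eta\rho^{3-\eta}\qquad(x\in\Ob,\ \rho,s>0).
\end{equation}

\begin{lemma}[cells]\label{lem:cells}
There is $K\ge2$ such that for all $x\in\Ob$ and $\rho>0$ there is a domain $D=D(x,\rho)$ with $O(x,\rho)\subseteq D\subseteq O(x,K\rho)$ and the following properties.
\begin{enumerate}
\item There is a linear operator $\cB_D$ that maps mean value free $g\in L^m(D)$ to $W^{1,m}_0(D)^3$, with $\Div\cB_Dg=g$ and $\|\nabla\cB_Dg\|_m\les\|g\|_m$, for all $1<m<\infty$.
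\item For $\phi\in H^1(O)$ one has $\|\phi-(\phi)_D\|_{L^2(D)}\les\|\nabla\phi\|_{L^{6/5}(D)}\les\rho\|\nabla\phi\|_{L^2(D)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\rho\le2\diam O$. Pick $z\in O(x,\rho)$ with $\delta(z)\gtrsim\rho$. Join each $y\in O(x,\rho)$ to $z$ by a curve $\Gamma_y$ as above, of length $\ell\les\rho$. Put $\varrho\coloneqq\min(\delta,\rho)$. Then $\varrho(\Gamma_y(t))\gtrsim t$. Indeed, if $\ell-t\le\delta(z)/2$, then $\delta(\Gamma_y(t))\ge\delta(z)/2$, and otherwise $\ell-t\gtrsim t$.

Let $D$ be the union of the balls $B(w,\varrho(w))$ with $w$ on one of these curves. From a point of such a ball, go straight to $w$ and then follow the curve to $z$. Since $\varrho$ is $1$-Lipschitz, the distance to $\partial D$ along this path is at least a constant times the length travelled. So $D$ is a John domain with a uniform constant. On John domains (1) holds by~\cite{ADM} or~\cite[Thm.~5.2]{DRS}. Finally, (2) follows from $(\phi,g)=-(\nabla\phi,\cB_Dg)$ and $\|\cB_Dg\|_6\les\|g\|_2$.
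\end{proof}

\subsection{Operator theoretic setup}

Let $\cV\coloneqq\{v\in H^1_0(O)^3:\Div v=0\}$, let $\cH$ be its closure in $L^2$, and let $\PP$ be the orthogonal projection onto $\cH$. Elements of $\cH$ are orthogonal to $\nabla\psi$ for all $\psi\in H^1(O)$. The Stokes operator $A\colon\cV\to\cV'$ is given by $\langle Aw,v\rangle=(\nabla w,\nabla v)$. Its part in $\cH$ is self-adjoint with domain $\mathsf D(A)$. We write $\PP(f_1+\Div f_2)$ for the functional $v\mapsto(f_1,v)-(f_2,\nabla v)$ on $\cV$.

\begin{definition}
A triple $(w,p,F)\in\cV\times L^2\times L^2$ \textbf{solves the Stokes system in a ball $B$} if
\begin{equation}\label{eq:stokes}
(F,v)+(\nabla w,\nabla v)=(p,\Div v)
\end{equation}
for all $v\in H^1_0(O)^3$ that vanish outside $B$.
\end{definition}

By Lemma~\ref{lem:cells} with $D=O$, every functional on $H^1_0(O)^3$ that annihilates $\cV$ has the form $v\mapsto(p,\Div v)$ with $p\in L^2$. In particular, each $w\in\mathsf D(A)$ has a pressure $p_w$ such that $(w,p_w,-Aw)$ solves the Stokes system in every ball.

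\begin{lemma}\label{lem:necas}
Let $(w,p,F)$ solve the Stokes system in $B(x,K\rho)$ and let $D=D(x,\rho)$. Then
\[
\|p-(p)_D\|_{L^2(D\cap B(y,\sigma))}\les\min(\sigma,\rho)\|F\|_{L^2(D)}+\|\nabla w\|_{L^2(D)}\qquad(y\in\R^3,\ \sigma>0).
\]
\end{lemma}

\begin{proof}
Let $g\in L^2(D)$ vanish outside $B(y,\sigma)$ and put $v\coloneqq\cB_D(g-(g)_D)$. Then $\|\nabla v\|_2\les\|g\|_2$ and $\|v\|_2\les\|\nabla v\|_{6/5}\les\|g\|_{6/5}\les\min(\sigma,\rho)\|g\|_2$. Insert $v$ into~\eqref{eq:stokes}.
\end{proof}

\subsection{Neumann exponents}

Call $q\in H^1(O)$ \emph{Neumann harmonic} in a ball $B$ if $(\nabla q,\nabla\psi)=0$ for all $\psi\in H^1(O)$ that vanish outside $B$.

\begin{definition}\label{def:exponent}
For $U\subseteq\Ob$ let $\alpha(U)$ be the supremum of all $a\in[0,1]$ such that
\begin{equation}\label{eq:degiorgi}
\|\nabla q\|_{x,\sigma}\les(\sigma/\rho)^{\frac12+a}\|\nabla q\|_{x,\rho}
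\end{equation}
for all $x\in U$, all $0<\sigma\le\rho$ and all $q$ that are Neumann harmonic in $B(x,\rho)$. The \textbf{Neumann exponent} of $O$ is $\alpha(O)\coloneqq\alpha(\Ob)$. For $x_0\in\Ob$ let $\alpha(x_0)$ be the supremum of $\alpha(U)$ over all relative neighborhoods $U$ of $x_0$.
\end{definition}

It suffices to check~\eqref{eq:degiorgi} for small $\rho$, since $q$ is constant if $\rho>\diam O$. By compactness, $\alpha(O)=\inf_{x_0}\alpha(x_0)$. De Giorgi's theorem holds for the Neumann Laplacian on uniform domains~\cite{BCE,GSC}, which means that
\[
\alpha(O)>0.
\]

\begin{remark}\label{rem:exponents}
The following cases will be used in Section~\ref{sec:holder}.
\begin{enumerate}
\item If $x_0\in O$, then $\alpha(x_0)=1$.
\item Suppose that $O$ is the region above an $M$-Lipschitz graph near $x_0$. Flattening and even reflection give an equation whose coefficients differ from the identity by $O(M)$. Comparison with harmonic functions yields $\|\nabla q\|_{x,\theta\rho}\les(\theta^{3/2}+M)\|\nabla q\|_{x,\rho}$. So $\alpha(x_0)\to1$ as $M\to0$, and $\alpha(x_0)=1$ if $\partial O$ is $C^1$ near $x_0$.
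\item If $\PP$ is bounded on $L^m$ for some $m>3$, then $\alpha(O)\ge1-3/m$. Indeed, for a cut-off function $\xi$ one has $\nabla(\xi(q-c))=(1-\PP)[(q-c)\nabla\xi+\cB_D(\nabla\xi\cdot\nabla q)]$. Two applications of this identity give a reverse H\"older inequality for $\nabla q$ with exponent $m$. On convex domains every $m<\infty$ is allowed~\cite{GS10}, so that $\alpha(O)=1$.
\end{enumerate}
\end{remark}

From now on we fix a set $U\subseteq\Ob$ and exponents
\[
0<\alpha<\alpha(U),\qquad0<\alpha_0<\min\bigl(\alpha(O),\tfrac12\bigr),\qquad\mu\coloneqq\tfrac12+\alpha,\qquad\mu_0\coloneqq\tfrac12+\alpha_0.
\]
The choice $U=\Ob$, $\alpha=\alpha_0$ is always allowed, and it suffices for the main theorem.

\section{Review of the local energy inequality}

A \emph{Leray--Hopf solution} with datum $u_0\in\cH$ is a real $u\in L^2(0,\infty;\cV)$, weakly continuous from $[0,\infty)$ to $\cH$, that satisfies $u(0)=u_0$, the equation $\partial_tu+Au+\PP(u\cdot\nabla u)=0$ in $\cV'$, and
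\[
\|u(t)\|_2^2+2\int_0^t\|\nabla u\|_2^2\le\|u_0\|_2^2\qquad(t\ge0).
\]
We put $u(t)=0$ for $t<0$. In~\cite{Breit,CKN,Seregin,SSS} such a solution is called suitable if it has a sufficiently integrable pressure and if
\begin{equation}\label{eq:classical}
\int\chi|u|^2(t_2)+2\iint_{t<t_2}\chi|\nabla u|^2\le\iint_{t<t_2}|u|^2(\partial_t\chi+\Delta\chi)+(|u|^2+2p)\,u\cdot\nabla\chi
\end{equation}
for all test functions $\chi\ge0$.

\begin{remark}
Neither of the known ways of handling the pressure in~\eqref{eq:classical} is available to us. In a general domain the pressure is only known to be the time derivative of a function~\cite[Ch.~V]{Sohr}. Wolf~\cite{Wolf} removes the bad part by adding a harmonic gradient to $u$, but this destroys the boundary condition.
\end{remark}

For a solution of the \emph{linear} Stokes equations, however, the left-hand side of~\eqref{eq:classical} is a bounded quadratic form of the initial value, in any domain. In Section~\ref{sec:suitable} we take this form as the main term and show that the remainder is cubic and subcritical.

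\section{Decay estimates for the Stokes operator}

\subsection{Philosophy behind the pressure estimate}

To estimate $(p,g)$ one would like to solve the Neumann problem $\Delta\phi=g$ and test~\eqref{eq:stokes} with $\nabla\phi$. If $F\in\cH$, then $(F,\nabla\phi)=0$ and the force drops out. This is our conservation property. But $\nabla\phi$ does not vanish on $\partial O$. So we split $g$ into the divergence of a field that lives at distance $r$ from $\partial O$, for which the conservation property nearly holds, and atoms of size $r$ along $\partial O$. The resulting defect has the profile $(1+\delta/r)^{-1}$, and porosity makes it small.

\subsection{The pressure estimate}

\begin{proposition}\label{prop:pressure}
There is $\gamma\in(0,1)$ with the following property. Let $x\in U$ and $0<r\le\sigma\le\rho$. If $(w,p,F)$ solves the Stokes system in $B(x,2K\rho)$ and $F\in\cH$, then
\[
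\inf_c\|p-c\|_{L^2(O(x,\sigma))}\les\Bigl(\sigma\Bigl(\frac\sigma\rho\Bigr)^\mu+\rho\Bigl(\frac r\rho\Bigr)^\gamma\Bigr)\bigl\||F|+r^{-1}|\nabla w|\bigr\|_{x,2K\rho}.
\]
\end{proposition}

\begin{proof}
We may assume that all functions are real and that $h\coloneqq|F|+r^{-1}|\nabla w|$ satisfies $\|h\|_{x,2K\rho}=1$. Let $g$ be mean value free, vanish outside $O(x,\sigma)$ and satisfy $\|g\|_2=1$. We have to estimate $(p,g)$. Let $\phi\in H^1(O)$ solve
\begin{equation}\label{eq:neumann}
(\nabla\phi,\nabla\psi)=-(g,\psi)\qquad(\psi\in H^1(O)).
\end{equation}
By Lemma~\ref{lem:cells}, $\|\nabla\phi\|_2\les\sigma$.

\textbf{Step 1. The far field.} If $G\in L^2$ agrees on $B(x,\rho)$ with an element of $\cH$, then
\begin{equation}\label{eq:far}
|(G,\nabla\phi)|\les\sigma(\sigma/\rho)^\mu\|G\|_2.
\end{equation}
Indeed, let $\nabla q$ be the orthogonal projection of $G$ onto $\nabla H^1(O)$. Then $q$ is Neumann harmonic in $B(x,\rho)$, and $|(G,\nabla\phi)|=|(g,q)|\les\sigma\|\nabla q\|_{x,K\sigma}$. Now use~\eqref{eq:degiorgi} if $K\sigma\le\rho$, and $\|\nabla q\|_2\le\|G\|_2$ in either case.

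\textbf{Step 2. The size of the defect.} We claim that
\begin{equation}\label{eq:defect}
\Xi\coloneqq\|(1+\delta/r)^{-1}\nabla\phi\|_{x,3\rho}\les\rho(r/\rho)^\gamma.
\end{equation}
Put $G\coloneqq\cB_{D(x,\sigma)}g$. Then $\|G\|_6\les1$ and $(\nabla\phi,\nabla\psi)=(G,\nabla\psi)$ for $\psi\in H^1(O)$. Caccioppoli's inequality and Lemma~\ref{lem:cells}(2) give, for all balls $B\subseteq\R^3$,
\[
\Bigl(\fint_B|\nabla\phi|^2\Bigr)^{\frac12}\les\Bigl(\fint_{5KB}|\nabla\phi|^{\frac65}\Bigr)^{\frac56}+\Bigl(\fint_{5KB}|G|^2\Bigr)^{\frac12}.
\]
By Gehring's lemma~\cite[Ch.~V]{Giaquinta} there is $m\in(2,6]$, depending only on $O$, such that
\[
\Bigl(\fint_{B(x,3\rho)}|\nabla\phi|^m\Bigr)^{\frac1m}\les\rho^{-\frac32}\|\nabla\phi\|_2+\rho^{-\frac12}\|G\|_6\les\rho^{-\frac12}.
\]
Let $\frac1\ell=\frac12-\frac1m$. The layer cake formula and~\eqref{eq:strip} give $\int_{O(x,3\rho)}(1+\delta/r)^{-\ell}\les\rho^3(r/\rho)^\eta$. H\"older's inequality yields~\eqref{eq:defect} with $\gamma=\eta/\ell$.

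\textbf{Step 3. Splitting $g$.} Choose Lipschitz cut-off functions with values in $[0,1]$ as follows. Let $\xi=1$ on $B(x,\rho)$, $\xi=0$ outside $B(x,2\rho)$ and $|\nabla\xi|\les1/\rho$. Let $\zeta=0$ on $\{\delta\le r\}$, $\zeta=1$ on $\{\delta\ge2r\}$ and $|\nabla\zeta|\les1/r$. Let $(\psi_j)$ be a partition of unity on $\R^3$, subordinate to balls of radius $r/2$ with bounded overlap, with $|\nabla\psi_j|\les1/r$. Then
\[
g=\Div v+\sum_ja_j-\nabla\xi\cdot\nabla\phi,\qquad v\coloneqq\zeta\xi\nabla\phi,\qquad a_j\coloneqq\Div\bigl(\psi_j(1-\zeta)\xi\nabla\phi\bigr).
\]
Testing~\eqref{eq:neumann} with $\psi_j(1-\zeta)\xi$ and with $\xi$ shows that $a_j$ and $\nabla\xi\cdot\nabla\phi$ are mean value free. Each non-zero $a_j$ vanishes outside some $O(x_j,r)$ with $x_j\in O(x,2\rho)$, and $\sum_j\|a_j\|_2^2\les1+r^{-2}\Xi^2$. Hence Lemma~\ref{lem:necas} gives
\[
\sum_j|(p,a_j)|\les\sum_jr\|h\|_{x_j,Kr}\|a_j\|_2\les r+\Xi.
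\]
Interior regularity for $\Delta\phi=g$, applied on balls of radius comparable to $\min(\delta,\rho)$, shows that $v\in H^1_0(O)^3$ with $r\|\nabla v\|_2\les r+\Xi$. By~\eqref{eq:stokes},
\[
(p,\Div v)=(\xi F,\nabla\phi)-(F,(1-\zeta)\xi\nabla\phi)+(\nabla w,\nabla v),
\]
and the last two terms are $O(r+\Xi)$. Altogether, for any constant $c$,
\[
(p,g)=\bigl(\xi F-(p-c)\nabla\xi,\nabla\phi\bigr)+O(r+\Xi).
\]
By Lemma~\ref{lem:necas} we can choose $c$ with $\|p-c\|_{L^2(O(x,2\rho))}\les\rho$. Then $\xi F-(p-c)\nabla\xi$ is bounded in $L^2$ and equals $F$ on $B(x,\rho)$. We conclude by~\eqref{eq:far} and~\eqref{eq:defect}.
\end{proof}

\subsection{Off-diagonal estimates}

\begin{proposition}\label{prop:decay}
Let $\lambda\ne0$ with $|\arg\lambda|\le\frac{3\pi}4$ and put $r\coloneqq|\lambda|^{-1/2}$. Let $u=(\lambda+A)^{-1}\PP(f_1+r\Div f_2)$ with $f_1,f_2\in L^2$, and put $h\coloneqq|u|+r|\nabla u|$. If $x\in U$ and $f_1,f_2$ vanish on $B(x,\rho)$, then
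\[
\|h\|_{x,\sigma}\les(\sigma/\rho)^\mu\|h\|_{x,\rho}\qquad(r\le\sigma\le\rho).
\]
\end{proposition}

\begin{proof}
There is $p\in L^2$ such that $(u,p,\lambda u)$ solves the Stokes system in $B(x,\rho)$. Let $\rho'\le\rho$, let $\theta\le1/(4K)$ and suppose that $\sigma\coloneqq\theta\rho'\ge r$. Test with $\xi^2u$, where $\xi$ is a cut-off function between $B(x,\sigma)$ and $B(x,2\sigma)$. Since $|\lambda a+b|\gtrsim|\lambda|a+b$ for $a,b\ge0$, we get
\[
\|h\|_{x,\sigma}\les\frac{r^2}\sigma\inf_c\|p-c\|_{L^2(O(x,2\sigma))}+\frac r\sigma\|h\|_{x,2\sigma}.
\]
Pick $\mu'\in(\mu,\frac12+\alpha(U))$. Apply Proposition~\ref{prop:pressure} with exponent $\mu'$ and radii $2\sigma$ and $\rho'/(2K)$. As $|\lambda u|+r^{-1}|\nabla u|=r^{-2}h$, this gives
\[
\|h\|_{x,\theta\rho'}\le C\bigl(\theta^{\mu'}+\theta^{-1}(r/\rho')^\gamma\bigr)\|h\|_{x,\rho'}.
\]
Fix $\theta$ with $2C\theta^{\mu'}\le\theta^\mu$, and then $N\ge1/\theta$ with $2C\theta^{-1}N^{-\gamma}\le\theta^\mu$. We obtain $\|h\|_{x,\theta\rho'}\le\theta^\mu\|h\|_{x,\rho'}$ for $Nr\le\rho'\le\rho$. Iterate this, and use monotonicity for radii between $r$ and $Nr$.
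\end{proof}

\begin{proposition}\label{prop:semigroup}
Let $k\ge0$ be an integer, $s>0$ and $r\coloneqq\sqrt s$. For $f_1,f_2\in L^2$ put
\begin{equation}\label{eq:w}
w\coloneqq(sA)^k\e^{-sA}\PP(f_1+r\Div f_2),\qquad G\coloneqq|f_1|+|f_2|,\qquad h\coloneqq|w|+r|\nabla w|.
\end{equation}
Let $x\in U$ and $\sigma\ge r$. Then
\begin{equation}\label{eq:L1}
\|h\|_{x,\sigma}\les T_\mu(G;x,\sigma).
\end{equation}
If $G$ vanishes outside $B(x,R)$ with $R\ge r$, and if $y\in\Ob$ satisfies $\rho\coloneqq\frac12|x-y|\ge\max(R,\sigma)$, then
\begin{equation}\label{eq:L2}
\|h\|_{y,\sigma}\les(\sigma/\rho)^{\mu_0}(R/\rho)^\mu\|G\|_2.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1. Resolvents.} In the setting of Proposition~\ref{prop:decay} consider
\[
M_\lambda(f_1,f_2)\coloneqq\lambda\,(u,-r\nabla u).
\]
These operators are uniformly bounded on $L^2$ by the energy estimate, and $M_\lambda^*=M_{\bar\lambda}$. We show that they satisfy both bounds. For~\eqref{eq:L1}, split the data into dyadic annuli around $x$ and apply Proposition~\ref{prop:decay} to each piece. For~\eqref{eq:L2}, the data vanish on $B(y,\rho)$, so Proposition~\ref{prop:decay} at $y$ gives the factor $(\sigma/\rho)^{\mu_0}$. It remains to bound the norm of $1_{B(y,\rho)}M_\lambda1_{B(x,R)}$. Its adjoint acts on data that vanish on $B(x,\rho)$, so Proposition~\ref{prop:decay} at $x$ gives the factor $(R/\rho)^\mu$.

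\textbf{Step 2. The semigroup.} Write
\[
(sA)^k\e^{-sA}=\frac1{2\pi\mathrm i}\int(-s\lambda)^k\e^{s\lambda}(\lambda+A)^{-1}\dd\lambda.
\]
The contour consists of the arc $|\lambda|=1/s$, $|\arg\lambda|\le\frac{3\pi}4$, and the two rays that leave its endpoints radially. On it we have $|\lambda|^{-1/2}\le r$, so Step~1 applies to the radii $\sigma$ and $R$. Replacing $|\lambda|^{-1/2}$ by $r$ in front of $\Div f_2$ and $\nabla u$ costs at most the factor $s|\lambda|$. The exponential absorbs it.
\end{proof}

\subsection{Molecules}

\begin{definition}
For $x\in U$ and $R>0$ the \textbf{molecular norm} $\|m\|_{\cM(x,R)}$ is the least $C$ such that
\[
\|m\|_{y,\sigma}\le C(\sigma/\rho)^{\mu_0}(R/\rho)^\mu\qquad\bigl(y\in\Ob,\ \rho=R+|x-y|,\ 0<\sigma\le\rho/4\bigr).
\]
\end{definition}

\begin{lemma}\label{lem:molecule}
In the notation~\eqref{eq:w}, let $x\in U$ and $R\ge r$. Suppose that $G$ vanishes outside $B(x,KR)$ and that $\|G\|_{y,\sigma}\le\min(1,\sigma/R)$ for all $y\in\Ob$ and $\sigma\ge r$. Then $\|w\|_{\cM(x,R)}\les1$.
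\end{lemma}

\begin{proof}
Let first $\sigma\ge r$. If $|x-y|\le8KR$, use~\eqref{eq:L1} at $y$ with exponent $\mu_0<1$. It gives
\[
\|h\|_{y,\sigma}\les\sum_j2^{-j\mu_0}\min(1,2^j\sigma/R)\les(\sigma/R)^{\mu_0}.
\]
If $|x-y|>8KR$, use~\eqref{eq:L2}. For $\sigma<r$, Sobolev's inequality gives $\|w\|_{y,\sigma}\les(\sigma/r)\|h\|_{y,r}$, and we apply the preceding bounds with radius $r$.
\end{proof}

Molecules can be paired with the convection term. This rests on a subcritical form of the Fefferman--Phong inequality.

\begin{lemma}\label{lem:multiplier}
Let $0<\epsilon<1$. Suppose that $b$ vanishes outside $B(x,\rho)$ and that $\|b\|_{y,\sigma}\le(\sigma/\rho)^{1/2+\epsilon}$ for all $y$ and $\sigma$. Then
\[
\|ab\|_2\les\rho^{-\frac32}\|a\|_{x,2\rho}^\epsilon\bigl\||a|+\rho|\nabla a|\bigr\|_{x,2\rho}^{1-\epsilon}\qquad(a\in H^1(\R^3)).
\]
\end{lemma}

\begin{proof}
By scaling, $\rho=1$. On a cube between $B(x,1)$ and $B(x,2)$ expand $a=\sum_{j\ge0}a_j$ into dyadic martingale differences. Each $a_j$ is constant on cubes of side comparable to $2^{-j}$, so $\|a_jb\|_2\les2^{j(1-\epsilon)}\|a_j\|_2$. Moreover $\|a_j\|_2\les\min(\|a\|_{L^2},2^{-j}\|a\|_{H^1})$, with norms taken on the cube. Sum in $j$.
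\end{proof}

We apply this with $\epsilon=\alpha_0$ to the restrictions of $m$ to $B(x,R)$ and to the dyadic annuli around it.

\begin{corollary}\label{cor:trilinear}
Let $\|m\|_{\cM(x,R)}\le1$ and put $\rho_j\coloneqq2^{j+1}R$. For $u\in\cV$,
\[
\int|u||\nabla u||m|\les\sum_{j\ge0}2^{-j\mu}\rho_j^{-\frac32}\|\nabla u\|_{x,\rho_j}\|u\|_{x,\rho_j}^{\alpha_0}\bigl\||u|+\rho_j|\nabla u|\bigr\|_{x,\rho_j}^{1-\alpha_0}.
\]
\end{corollary}

\section{Suitable solutions}\label{sec:suitable}

\subsection{Relevant definitions}

From here on all functions are real. Fix $\chi\in C_c^\infty(\R^3\times\R)$ and a final time $t_2$. For $t\le t_2$ consider the \textbf{local energy}
\[
\cE_t[v,w]\coloneqq\int(\chi\,v\cdot w)(t_2)+2\int_t^{t_2}\!\!\int\chi\,\nabla v:\nabla w,\qquad\cE_t[v]\coloneqq\cE_t[v,v].
\]
By the energy identity for the Stokes semigroup there is a bounded operator $W(t)$ on $\cH$ with
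\[
(W(t)f,g)=\cE_t\bigl[\e^{-(\cdot-t)A}f,\ \e^{-(\cdot-t)A}g\bigr]\qquad(f,g\in\cH).
\]
The \textbf{correction operator} $S(t)\colon\cH\to L^2$ is
\[
S(t)f\coloneqq W(t)f-\chi(t)f.
\]

\begin{definition}\label{def:suitable}
A Leray--Hopf solution $u$ is \textbf{suitable} if for all $0\le t_1<t_2$ and all non-negative $\chi\in C_c^\infty(\R^3\times(t_1,\infty))$,
\begin{equation}\label{eq:LEI}
\cE_{t_1}[u]\le\cE_{t_1}\bigl[\e^{-(\cdot-t_1)A}u(t_1)\bigr]+\int_{t_1}^{t_2}\!\!\int\Bigl(|u|^2u\cdot\nabla\chi-2(u\cdot\nabla u)\cdot S(t)u(t)\Bigr).
\end{equation}
\end{definition}

For smooth solutions,~\eqref{eq:LEI} is an identity, just like~\eqref{eq:classical}; see Step~1 in the proof of Theorem~\ref{thm:existence}. We do not need to compare the two notions for weak solutions. The last integral converges absolutely by Corollary~\ref{cor:trilinear} and the next proposition.

\subsection{The correction operator produces molecules}

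\begin{proposition}\label{prop:S}
Let $x\in U$ and $0\le t_2-t\le R^2$. Suppose that $\chi$ vanishes outside $B(x,R)\times\R$ and that
\[
R|\nabla\chi|+R^2|\nabla^2\chi|+R^2|\partial_t\chi|\le L.
\]
Then $\|S(t)f\|_{\cM(x,R)}\les L\,T_\mu(f;x,R)$ for all $f\in\cH$.
\end{proposition}

\begin{proof}
By linearity, $L=1$. Put $D\coloneqq D(x,R)$. For $0<s\le t_2-t$ write $r\coloneqq\sqrt s\le R$, $v\coloneqq\e^{-sA}f$ and $w\coloneqq\e^{-sA}g$, and evaluate $\chi$ at time $t+s$. Test the equation for $v$ with $\chi w$ and the equation for $w$ with $\chi v$. This gives
\begin{align*}
\frac{\mathrm d}{\mathrm ds}\int\chi\,v\cdot w+2\int\chi\,\nabla v:\nabla w
&=\int v\cdot w\,(\partial_t\chi+\Delta\chi)+(p_v,\nabla\chi\cdot w)+(p_w,\nabla\chi\cdot v)\\
&\eqqcolon(Z_sf,g).
\end{align*}
The functions $\nabla\chi\cdot v$ and $\nabla\chi\cdot w$ are mean value free, so constants may be subtracted from the pressures.

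\textbf{Step 1. A gain for small $s$.} We have $\||Av|+r^{-1}|\nabla v|\|_2\les s^{-1}\|f\|_2$. Proposition~\ref{prop:pressure} with $\sigma=R$ and $\rho=R(R/r)^{\gamma/2}$ gives
\[
\inf_c\|p_v-c\|_{L^2(O(x,R))}\les R\,(r/R)^{\gamma/4}s^{-1}\|f\|_2,
\]
and likewise for $p_w$. Therefore
\begin{equation}\label{eq:Za}
\|sZ_sf\|_2\les(r/R)^{\gamma/4}\|f\|_2.
\end{equation}
In particular, we can integrate down to $s=0$ and obtain
\begin{equation}\label{eq:Sformula}
S(t)f=-(1-\PP)(\chi(t)f)+\int_0^{t_2-t}Z_sf\dd s.
\end{equation}

\textbf{Step 2. A molecular bound.} We claim that
\begin{equation}\label{eq:Zb}
\|sZ_s\PP f\|_{\cM(x,R)}\les T_\mu(f;x,R)\qquad(f\in L^2).
\end{equation}
Normalize the right-hand side to $1$ and let $v\coloneqq\e^{-sA}\PP f$. By~\eqref{eq:L1},
\[
\bigl\||v|+r|\nabla v|+s|Av|\bigr\|_{x,KR}\les1.
\]
Put $b\coloneqq\cB_D(\nabla\chi\cdot v)$, so that $\|b\|_6\les\|\nabla b\|_2\les R^{-1}$. Since $(p_w,\nabla\chi\cdot v)=(\nabla w,\nabla b)-(Aw,b)$, we have
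\[
sZ_s\PP f=\e^{-sA}\PP(f_1+r\Div f_2)-sA\e^{-sA}\PP b,
\]
where
\[
f_1\coloneqq s\,v\,(\partial_t\chi+\Delta\chi)+s\,(p_v-(p_v)_D)\nabla\chi,\qquad f_2\coloneqq-r\nabla b.
\]
The functions $f_1$, $f_2$ and $b$ vanish outside $B(x,KR)$. On a ball of radius $\sigma\ge r$ their $L^2$ norms are $O(\min(1,\sigma/R))$. For $b$ this is H\"older's inequality, for the pressure term it is Lemma~\ref{lem:necas}, and the remaining terms are $O(r/R)$ in $L^2(O)$. Now Lemma~\ref{lem:molecule} gives~\eqref{eq:Zb}.

\textbf{Step 3. Interpolation.} Split $f=\sum_kf^k$, where $f^0$ lives on $B(x,R)$ and $f^k$ on $B(x,2^kR)\setminus B(x,2^{k-1}R)$. The bound~\eqref{eq:Zb} is also valid with slightly larger exponents $\mu'>\mu$ and $\mu_0'>\mu_0$. Thus, for $y$, $\rho$ and $\sigma$ as in the molecular norm,
\[
\|sZ_s\PP f^k\|_{y,\sigma}\les\min\Bigl((r/R)^{\gamma/4},\ (\sigma/\rho)^{\mu_0'}(R/\rho)^{\mu'}2^{-k\mu'}\Bigr)\|f^k\|_2.
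\]
Take a geometric mean with a small weight $\vartheta$ on the first entry, such that $(1-\vartheta)\mu'\ge\mu$ and $(1-\vartheta)\mu'_0\ge\mu_0$. Summation in $k$ yields
\[
\|Z_sf\|_{\cM(x,R)}\les s^{-1}(r/R)^{\vartheta\gamma/4}\,T_\mu(f;x,R).
\]
This is integrable over $0<s<R^2$.

\textbf{Step 4. The gradient part.} It remains to treat the first term in~\eqref{eq:Sformula}. Let $b\coloneqq\cB_D(\nabla\chi(t)\cdot f)$. Then $\chi(t)f-b\in\cH$; this is clear for $f\in\cV$ and follows in general by density. Hence $(1-\PP)(\chi(t)f)=b-\PP b$. As $\|b\|_6\les R^{-1}\|f\|_{x,R}$, the molecular norm of $b$ is $O(\|f\|_{x,R})$. The same holds for $\e^{-sA}\PP b$ by Lemma~\ref{lem:molecule}, and we let $s\to0$.
\end{proof}

\subsection{Existence}

\begin{theorem}\label{thm:existence}
For every $u_0\in\cH$ there is a suitable solution with datum $u_0$.
\end{theorem}

\begin{proof}
We use Leray's regularization. Let $J_n$ be mollification at scale $1/n$, applied to zero extensions. Galerkin's method gives $u_n\in C([0,\infty);\cH)\cap L^2(0,\infty;\cV)$ with
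\[
\partial_tu_n+Au_n+\PP N_n=0,\qquad N_n\coloneqq(J_nu_n)\cdot\nabla u_n\in L^2(0,\infty;L^2),\qquad u_n(0)=u_0,
\]
and $u_n$ satisfies the energy identity. By the Aubin--Lions lemma, a subsequence converges to a Leray--Hopf solution $u$; see~\cite[Ch.~V]{Sohr} for this standard scheme. On bounded time intervals the convergence is weak in $L^2_t\cV$ and strong in $L^2_{t,x}$ and $L^3_{t,x}$. Moreover $u_n(t)\to u(t)$ in $\cH$, weakly for every $t$ and strongly for almost every $t$.

\textbf{Step 1. An identity for $u_n$.} Let $u_n^t$ agree with $u_n$ on $[t_1,t]$ and with $\e^{-(\cdot-t)A}u_n(t)$ on $[t,t_2]$. By Duhamel's formula,
\[
u_n^t=u_n^{t_1}-\int_{t_1}^ty_\tau\dd\tau,\qquad y_\tau\coloneqq1_{[\tau,t_2]}\,\e^{-(\cdot-\tau)A}\PP N_n(\tau).
\]
This is a Bochner integral in $L^2(t_1,t_2;\cV)\times\cH$, where the second component is the value at $t_2$. The form $\cE_{t_1}$ is bounded on this space. So $t\mapsto\cE_{t_1}[u_n^t]$ is absolutely continuous, with derivative
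\[
-2\cE_{t_1}[u_n^t,y_t]=-2\bigl(W(t)u_n(t),N_n(t)\bigr).
\]
We integrate in $t$ and use $-2(\chi u_n,N_n)=\int|u_n|^2J_nu_n\cdot\nabla\chi$. This gives
\[
\cE_{t_1}[u_n]=\cE_{t_1}\bigl[\e^{-(\cdot-t_1)A}u_n(t_1)\bigr]+\int_{t_1}^{t_2}\!\!\int\Bigl(|u_n|^2J_nu_n\cdot\nabla\chi-2N_n\cdot S(t)u_n(t)\Bigr).
\]

\textbf{Step 2. The limit.} The left-hand side is weakly lower semicontinuous. The linear term converges, because $\chi$ vanishes near $t_1$ and $\e^{-sA}\colon\cH\to\cV$ is compact for $s>0$. The term with $\nabla\chi$ converges by the convergence in $L^3_{t,x}$.

For the last term apply Proposition~\ref{prop:S} with $U=\Ob$ and a large $R$. Together with Lemma~\ref{lem:multiplier} it gives
\[
\bigl\||a|\,|S(t)f|\bigr\|_2\le C\|a\|_2^{\alpha_0}\|a\|_{H^1}^{1-\alpha_0}\|f\|_2\qquad(t_1\le t\le t_2).
\]
Use this with $(a,f)=(J_nu_n-u,u_n)$ and H\"older's inequality in time. Use it also with $(a,f)=(u,u_n-u)$ and dominated convergence. It follows that $J_nu_n\otimes Su_n\to u\otimes Su$ in $L^2_{t,x}$. Since $\nabla u_n\to\nabla u$ weakly, the last term converges as well.
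\end{proof}

\section{Partial regularity}

\subsection{Precise result and strategy of the proof}

Let $u$ be a suitable solution. For $z=(x,t)\in\Ob\times(0,\infty)$ put
\[
E(z,\rho)\coloneqq\frac1\rho\iint_{Q(z,\rho)}|\nabla u|^2,\qquad\Lambda(z,\rho)\coloneqq E(z,\rho)+\frac1\rho\sup_{|t'-t|<\rho^2}\|u(t')\|_{x,\rho}^2.
\]
The energy inequality gives $\Lambda(z,\rho)\le2\rho^{-1}\|u_0\|_2^2$.

\begin{definition}
A point $z_0\in\Ob\times(0,\infty)$ is \textbf{regular} if there are $\beta,C>0$ such that $\Lambda(z,\rho)\le C\rho^{2\beta}$ for all $\rho>0$ and all $z$ in a relative neighborhood of $z_0$. Otherwise it is \textbf{singular}.
\end{definition}

\begin{theorem}\label{thm:main}
Let $O\subseteq\R^3$ be a bounded uniform domain. There is $\varepsilon_*>0$, depending only on $O$, such that the following holds for every suitable solution. If $z_0\in\Ob\times(0,\infty)$ and
\[
\limsup_{\rho\to0}E(z_0,\rho)\le\varepsilon_*,
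\]
then $z_0$ is regular. The set of singular points is relatively closed and has $\cP^1$-measure zero.
\end{theorem}

As~\eqref{eq:LEI} is non-local, we work with quantities that see all larger scales. For $0<\beta<\alpha$ put
\[
\Psi(z,R)\coloneqq\sup_{\rho\ge R}(R/\rho)^\beta\Lambda(z,\rho)^{\frac12},\qquad\Theta(z,R)\coloneqq\sum_{j\ge0}2^{-j(\alpha-\beta)}E(z,2^jR)^{\frac12}.
\]
Both are finite. The linear term in~\eqref{eq:LEI} decays from one scale to the next. The cubic terms are controlled by $\Psi^2\Theta$. So $\Psi$ obeys a linear recursion as long as $\Theta$ is small.

The decay of the linear term is expressed by the following condition: there is $R_0>0$ such that $v=\e^{-sA}f$ satisfies
\begin{equation}\label{eq:lin}
\|v\|_{x,\theta R}+\theta R\|\nabla v\|_{x,\theta R}\les\theta^\mu\,T_\mu(f;x,R)
\end{equation}
whenever $f\in\cH$, $x\in U$, $R\le R_0$, $\theta\le\frac12$ and $R^2/4\le s\le R^2$. This always holds for $\alpha=\alpha_0$. Indeed, by Sobolev's inequality the left-hand side is $O(\theta)\||v|+R|\nabla v|\|_{x,R}$, and~\eqref{eq:L1} applies. Larger values of $\alpha$ are needed only in Section~\ref{sec:holder}.

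\subsection{The recursion}

\begin{lemma}\label{lem:recursion}
Assume~\eqref{eq:lin}. Let $z=(x,t)$ with $x\in U$, let $R\le\min(R_0,\sqrt t)$ and let $\theta\le\frac14$. Then
\[
\Psi(z,\theta R)\le C\bigl(\theta^\beta+\theta^{-\frac32}\Theta(z,R)^{\frac12}\bigr)\Psi(z,R),
\]
where $C$ does not depend on $u$, $z$, $R$ and $\theta$.
\end{lemma}

\begin{proof}
Write $\Psi=\Psi(z,R)$ and $\Theta=\Theta(z,R)$. Choose $0\le\chi\le1$ with support in $Q(z,2\theta R)$ and $\chi=1$ on $Q(z,\theta R)$, such that $L\les\theta^{-2}$ in Proposition~\ref{prop:S}. Apply~\eqref{eq:LEI} with $t_1=t-R^2/2$ and $|t_2-t|<\theta^2R^2$. The supremum of its left-hand side over $t_2$ controls $\theta R\,\Lambda(z,\theta R)$. Since $\beta<\alpha$,
\begin{equation}\label{eq:tail}
T_\mu(u(t');x,R)\le R^{\frac12}\sum_j2^{-j\alpha}\Lambda(z,2^jR)^{\frac12}\les R^{\frac12}\Psi\qquad(t_1\le t'\le t_2).
\end{equation}
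We also use that $\||u|+\rho|\nabla u|\|_{L^2(Q(z,\rho))}\les\rho^{3/2}\Lambda(z,\rho)^{1/2}$.

\textbf{The linear term.} On the support of $\chi$, the time elapsed since $t_1$ lies between $R^2/4$ and $R^2$. By~\eqref{eq:lin} and~\eqref{eq:tail} this term is $O(\theta^{2\mu}R\Psi^2)$.

\textbf{The transport term.} We may subtract from $|u|^2$ its mean $c$ over $B=B(x,R)$. By the Sobolev--Poincar\'e inequality,
\[
\bigl\||u|^2-c\bigr\|_{L^{3/2}(B)}\|u\|_{L^3(B)}\les\|u\|_{x,R}\|\nabla u\|_{x,R}\,R^{-\frac12}\bigl\||u|+R|\nabla u|\bigr\|_{x,R}.
\]
After integration in time, this term is $O(\theta^{-1}R\,\Lambda(z,R)E(z,R)^{1/2})$, and hence $O(\theta^{-1}R\Psi^2\Theta)$.

\textbf{The correction term.} By Proposition~\ref{prop:S} and~\eqref{eq:tail}, $S(t')u(t')$ has molecular norm $O(\theta^{-2}R^{1/2}\Psi)$. Corollary~\ref{cor:trilinear} and the Cauchy--Schwarz inequality in time bound this term by a constant times
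\[
\theta^{-2}R^{\frac12}\Psi\sum_j2^{-j\mu}\rho_j^{\frac12}E(z,\rho_j)^{\frac12}\Lambda(z,\rho_j)^{\frac12}\les\theta^{-2}R\Psi^2\Theta.
\]

Altogether,
\[
\Lambda(z,\theta R)^{\frac12}\les\bigl(\theta^\alpha+\theta^{-\frac32}\Theta^{\frac12}\bigr)\Psi\qquad(0<\theta\le\tfrac14).
\]
In the supremum defining $\Psi(z,\theta R)$, use this with $\rho/R$ in place of $\theta$ if $\rho\le R/4$. If $\rho>R/4$, then $(\theta R/\rho)^\beta\Lambda(z,\rho)^{1/2}\les\theta^\beta\Psi$ directly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $U=\Ob$, $\alpha=\alpha_0$ and $\beta=\alpha_0/3$. Since $\alpha-\beta>\beta$, there is $C_0$ with $\Theta\le C_0\Psi$. By Lemma~\ref{lem:recursion} we can fix $\theta$ and then $\varepsilon_1>0$ such that
\begin{equation}\label{eq:contraction}
\Theta(z,R)\le\varepsilon_1\quad\Longrightarrow\quad\Psi(z,\theta R)\le\theta^{\beta/2}\Psi(z,R)
\end{equation}
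for all $z=(x,t)$ and $R\le\min(R_0,\sqrt t)$.

\textbf{Step 1. Smallness at $z_0$.} The function $E(z_0,\cdot)$ is bounded. By Fatou's lemma, $\limsup_{R\to0}\Theta(z_0,R)\les\varepsilon_*^{1/2}$. Choose $\varepsilon_*$ so small that this upper limit is less than $\varepsilon_1$. Then~\eqref{eq:contraction} gives $\Psi(z_0,R)\to0$ along a geometric sequence of radii.

\textbf{Step 2. Decay near $z_0$.} If $z\in Q(z_0,R)$ and $\rho\ge R$, then $Q(z,\rho)\subseteq Q(z_0,2\rho)$. Hence $\Psi(z,R)\le\sqrt2\,\Psi(z_0,2R)$. So there is a small $R$ such that $\Psi(z,R)\le\varepsilon_1/C_0$ for all $z\in Q(z_0,R)$ with $x\in\Ob$. By induction,~\eqref{eq:contraction} gives $\Psi(z,\theta^kR)\le\theta^{k\beta/2}\varepsilon_1/C_0$ for all $k$. Thus $\Lambda(z,\rho)\le C\rho^\beta$ for $\rho\le R$, uniformly in these $z$. For $\rho>R$ this follows from the energy inequality. So $z_0$ is regular.

\textbf{Step 3. The singular set.} It is closed by definition, and it is contained in the set where $\limsup_{\rho\to0}E(z,\rho)>\varepsilon_*$. Since $|\nabla u|^2$ is integrable on $\R^3\times\R$, the latter set is $\cP^1$-null by the Vitali covering argument in~\cite[Sec.~6]{CKN}.
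\end{proof}

\subsection{Singular times}

\begin{proposition}\label{prop:times}
A suitable solution has no singular point in $\Ob\times\{t_0\}$ if and only if $u\in L^4(I;\cV)$ for some open interval $I\ni t_0$.
\end{proposition}

\begin{proof}
If $u\in L^4(I;\cV)$, then
\[
E((x,t_0),\rho)\les\Bigl(\int_{|t-t_0|<\rho^2}\|\nabla u\|_2^4\Bigr)^{\frac12}\to0,
\]
and Theorem~\ref{thm:main} applies.

Conversely, by compactness of $\Ob$ there are $I$ and $\beta\in(0,1)$ with $\|u(t)\|_{y,\sigma}\le C\sigma^{1/2+\beta}$ for all $t\in I$, $y$ and $\sigma$. Lemma~\ref{lem:multiplier} gives $\|u\otimes u\|_2\le C\|\nabla u\|_2^{1-\beta}$ on $I$. By maximal regularity in the Hilbert space $\cV'$~\cite{deSimon}, $u\in L^m_{\mathrm{loc}}(I;\cV)$ implies $u\in L^{m/(1-\beta)}_{\mathrm{loc}}(I;\cV)$. Start with $m=2$ and iterate.
\end{proof}

\section{Continuity at Lipschitz points}\label{sec:holder}

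Call $x_0\in\Ob$ a \emph{Lipschitz point} if $x_0\in O$, or if $O$ is the region above a Lipschitz graph near $x_0$.

\begin{theorem}\label{thm:holder}
Let $O$ be a bounded uniform domain and let $x_0$ be a Lipschitz point with
\[
\alpha(x_0)+\alpha(O)>1.
\]
If $(x_0,t_0)$ is a regular point of a suitable solution $u$, then $u$ is H\"older continuous in a relative neighborhood of $(x_0,t_0)$ in $\Ob\times(0,\infty)$.
\end{theorem}

By Remark~\ref{rem:exponents}, the condition on the exponents holds at every interior point and at every point near which $\partial O$ is $C^1$. Together with Theorem~\ref{thm:main} we obtain the following.

\begin{corollary}\label{cor:classical}
Let $O$ be a bounded Lipschitz domain with $\alpha(O)>\frac12$. This is the case if $O$ is $C^1$, if $O$ is convex, if the local Lipschitz constants of $\partial O$ are small, or if $\PP$ is bounded on $L^m$ for some $m>6$. Then every suitable solution is locally H\"older continuous in $\Ob\times(0,\infty)$ outside a closed set of $\cP^1$-measure zero.
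\end{corollary}

\subsection{Stationary regularity}

We use the following theorem of Brown and Shen~\cite[Thm.~2.9]{BS}; see also~\cite[Thm.~1.3]{GK}. Let $D\subseteq\R^3$ be a bounded Lipschitz domain of unit size with connected boundary. There is $q\in(3,6]$ such that the solenoidal solution $v\in H^1_0(D)^3$ of $-\Delta v+\nabla\pi=f$ satisfies $\|\nabla v\|_q\le C\|f\|_{W^{-1,q}(D)}$. Both $q$ and $C$ depend only on the Lipschitz character of $D$.

\begin{lemma}\label{lem:stationary}
Let $x_0$ be a Lipschitz point. There are $q>3$, $C_1\ge2$ and $r_1>0$ such that, with $\nu\coloneqq1-3/q$,
\[
\|w\|_{L^\infty(B)}+r^\nu[w]_{C^\nu(B)}+r^{1-\frac3q}\|\nabla w\|_{L^q(B)}\les r^{-\frac32}\bigl\||w|+r|\nabla w|+r^2|Aw|\bigr\|_{x,C_1r}
\]
for all $w\in\mathsf D(A)$ and all $B=B(x,r)$ with $x\in\Ob\cap B(x_0,r_1)$ and $r\le r_1$.
\end{lemma}

\begin{proof}
Near $x_0$ there is a ball or a box above the graph, call it $D$, with $O(x,2r)\subseteq D\subseteq O(x,C_1r)$ and with uniform Lipschitz character after rescaling. Lemmas~\ref{lem:cells} and~\ref{lem:necas} hold for such $D$. Rescale to $r=1$ and normalize the right-hand side to $1$. Let $\xi$ be a smooth cut-off function between $B(x,1)$ and $B(x,2)$, and put $p\coloneqq p_w-(p_w)_D$. Then
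\[
-\Delta(\xi w)+\nabla(\xi p)=\xi Aw-2(\nabla w)\nabla\xi-w\Delta\xi+p\nabla\xi.
\]
The right-hand side is bounded in $L^2(D)\subseteq W^{-1,q}(D)$. Moreover $b\coloneqq\cB_D(\nabla\xi\cdot w)$ is bounded in $W^{1,6}_0(D)$. The quoted theorem bounds $\xi w-b$ in $W_0^{1,q}(D)$, and Morrey's embedding finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:holder}}

Since $\alpha(x_0)\ge\alpha(O)$, we have $\alpha(x_0)>\frac12$. So we can choose a relative neighborhood $U\subseteq B(x_0,r_1)$ of $x_0$ and our exponents $\alpha_0<\alpha$ such that $\alpha+\alpha_0>1$. Fix $\beta_*$ with
\[
1<2\beta_*<\alpha+\alpha_0.
\]
In particular $\beta_*<\alpha$. In this proof, constants may depend on $u$ and $(x_0,t_0)$.

\textbf{Step 1. Improved decay.} By Lemma~\ref{lem:stationary} with $r=R$, H\"older's inequality and~\eqref{eq:L1}, the left-hand side of~\eqref{eq:lin} is $O(\theta^{3/2}T_\mu(f;x,R))$. So~\eqref{eq:lin} holds.

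Define $\Psi$ and $\Theta$ with some $\beta\in(\beta_*,\alpha)$. As $(x_0,t_0)$ is regular, $\Theta(z,R)\to0$ as $R\to0$, uniformly for $z$ near $(x_0,t_0)$. By Lemma~\ref{lem:recursion} there is $\theta$ such that $\Psi(z,\theta R)\le\theta^{\beta_*}\Psi(z,R)$ for these $z$ and all small $R$. With the energy inequality for large radii, we obtain
\begin{equation}\label{eq:improved}
\Lambda(z,\rho)\les\rho^{2\beta_*}\qquad(\rho>0,\ z\text{ near }(x_0,t_0)).
\end{equation}

\textbf{Step 2. A dyadic splitting of Duhamel's formula.} Put $N\coloneqq u\cdot\nabla u$. Then $\PP N\in L^{4/3}(0,T;\cV')$ for every $T$. Choose $\varphi\in C_c^\infty((\frac14,4))$ with $\sum_{k\in\mathbb Z}\varphi(4^k\tau)=1$ for $\tau>0$. For dyadic $r$ set
\[
u_r(t)\coloneqq\int_0^\infty\varphi(\tau/r^2)\,\e^{-\tau A}\PP N(t-\tau)\dd\tau.
\]
Let $r_2$ be small. For almost every $t$ near $t_0$, Duhamel's formula gives
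\[
u(t)=\tilde u(t)-\sum_{r\le r_2}u_r(t).
\]
The series converges in $L^2$ for almost every $t$ by Young's inequality, since $\|\e^{-\tau A}\|_{\cV'\to\cH}\les\tau^{-1/2}$. The term $\tilde u$ involves the semigroup only at times bounded away from zero. Hence it is $C^1$ in $t$ with values in $\mathsf D(A)$, and it is H\"older continuous near $(x_0,t_0)$ by Lemma~\ref{lem:stationary}.

\textbf{Step 3. Estimate for $u_r$.} Let $z=(x,t)$ be near $(x_0,t_0)$ and put $R\coloneqq C_1r$. Let $w$ be $u_r(t)$ or $r^2\partial_tu_r(t)$. In the second case we let the derivative fall on $\varphi(\tau/r^2)\e^{-\tau A}$.

We estimate $\||w|+r|\nabla w|+r^2|Aw|\|_{x,R}$ by duality. This leads to integrals
\[
\int_{r^2/4}^{4r^2}|(N(t-\tau),m_\tau)|\dd\tau,\qquad m_\tau=(\tau A)^k\e^{-\tau A}\PP(f_1+\sqrt\tau\Div f_2),
\]
where $k\le2$ and the data are bounded in $L^2$ and vanish outside $B(x,R)$. By Lemma~\ref{lem:molecule}, $\|m_\tau\|_{\cM(x,R)}\les1$. Apply Corollary~\ref{cor:trilinear}, and then H\"older's inequality in time with exponents $2$, $\frac2{1-\alpha_0}$ and $\frac2{\alpha_0}$. The last of these produces the factor $r^{\alpha_0}$. Using~\eqref{eq:improved} and $\mu+\alpha_0>\frac12+2\beta_*$, we get
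\begin{align*}
\bigl\||w|+r|\nabla w|+r^2|Aw|\bigr\|_{x,R}
&\les\sum_j2^{-j\mu}\Bigl(\frac r{\rho_j}\Bigr)^{\alpha_0}\rho_j^{\frac12}\Lambda(z,\rho_j)\\
&\les r^{\frac12+2\beta_*}\sum_j2^{-j(\mu+\alpha_0-\frac12-2\beta_*)}\les r^{\frac12+2\beta_*}.
\end{align*}
By Lemma~\ref{lem:stationary},
\[
\|u_r(t)\|_{L^\infty(B(x,r))}+r^\nu[u_r(t)]_{C^\nu(B(x,r))}+r^2\|\partial_tu_r(t)\|_{L^\infty(B(x,r))}\les r^{2\beta_*-1}.
\]
As $2\beta_*>1$, the series $\sum_{r\le r_2}u_r$ converges uniformly near $(x_0,t_0)$. Its sum is H\"older continuous for the parabolic metric with every exponent below $\min(\nu,2\beta_*-1)$. By weak continuity of $u$, the identity in Step~2 then holds near $(x_0,t_0)$ for every $t$. \qed

\end{document}
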